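\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assum}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\C}{\mathbb{C}}
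\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\Dmod}{\text{\rm D-mod}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hig}{\mathrm{Higgs}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\IndL}{IndL}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\DR}{DR}

\title{Limit categories are classical limits of D-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
P\u{a}durariu and Toda introduced limit categories of cotangent stacks as conjectural classical limits of categories of D-modules. We prove that this interpretation is correct. For every smooth quotient stack, we construct a category over $\mathbb{A}^1/\Gm$ whose generic fiber is the category of D-modules and whose special fiber is the $\Gm$-equivariant limit category. If the stack has a good moduli space, or more generally if its cotangent stack has a suitable $\Theta$-stratification, then coherent D-modules and the limit category have matching semiorthogonal decompositions and the same algebraic and topological K-theory.

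These results apply to $\Bun_G$ for every reductive group $G$. Thus the automorphic category of the geometric Langlands correspondence degenerates to that of the Dolbeault geometric Langlands conjecture. We also show that the associated graded of every mixed Hodge module lies in the limit category.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Overview and main results}
On a smooth variety $X$, the order filtration degenerates coherent D-modules to coherent sheaves on $T^*X$, and by a theorem of Quillen~\cite{Q} the two categories have the same K-theory. Both statements fail for a smooth Artin stack $\X$, because the cotangent stack $\Omega_\X$ carries too many coherent sheaves. P\u{a}durariu and Toda~\cite{PT} used weight conditions, modeled on those of~\cite{SvdB,HLS}, to single out the \textit{limit category}
\[
\LL(\Omega_\X)\subset \Coh(\Omega_\X),
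\]
and they proposed it as the correct classical limit of D-modules on $\X$. This proposal is the basis of their form of the Dolbeault geometric Langlands conjecture. It is still stated as an expectation in Toda's recent paper~\cite{T}.

In this paper we turn the proposal into a theorem. We construct a degeneration from D-modules to the limit category, and we extend Quillen's theorem to stacks with $\LL(\Omega_\X)$ in place of $\Coh(T^*X)$. Both results hold for the moduli stack of $G$-bundles on a curve.

\subsection{Background}
Let $C$ be a smooth projective curve and $G$ a connected reductive group. Following Donagi--Pantev~\cite{DP}, one expects the geometric Langlands equivalence
\[
\IndCoh_\cN(\mathrm{LocSys}_{{}^LG})\simeq \Dmod(\Bun_G)
\]
to have a classical limit. The formulation given in~\cite{PT} is
\begin{equation}\label{eq:DGL}
\IndCoh_\cN(\Hig_{{}^LG}(w)^{\mathrm{ss}})_{-\chi}\simeq \IndL_\cN(\Hig_G(\chi))_w,
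\end{equation}
whose right-hand side is a limit category. Toda~\cite{T2,T3} proved it in type $A$ over open subsets of the Hitchin base. On the spectral side, the passage from the first equivalence to the second is given by $\lambda$-connections. On the automorphic side, the main evidence has been that limit categories and D-modules share formal properties: smooth pull-back, projective push-forward, compact generation, and $!$-extension along certain open immersions~\cite{PT,T}.

The introduction of~\cite{PT} also makes two concrete suggestions. It predicts that the two automorphic categories have the same topological K-theory, and it asks whether quasi-BPS categories have natural deformation quantizations. We address both below.

\subsection{The degeneration}
By a \textit{smooth quotient stack} we mean the quotient of a smooth quasi-projective complex variety by a linear algebraic group. For such a stack $\X$, let $\cD(\X)$ and $\cF(\X)$ be the dg-categories of coherent D-modules and of coherent filtered D-modules. Forgetting the filtration and taking the associated graded give functors
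\[
\cD(\X)\xleftarrow{\ \un\ }\cF(\X)\xrightarrow{\ \gr\ }\Coh(\Omega_\X).
\]
We define the \textit{quantum limit category} to be
\[
\LL_\hbar(\X):=\{M\in\cF(\X): \gr\, M\in \LL(\Omega_\X)\}.
\]
Its ind-completion is linear over $\QCoh(\Theta)$, where $\Theta=\mathbb{A}^1/\Gm$. We write $(-)|_1$, $(-)|_0$ and $(-)|_{B\Gm}$ for base change to the points $1$, $0$ and to the substack $0/\Gm$. A superscript $\gr$ denotes objects equivariant for the scaling action on $\Omega_\X$. A subscript $\cN$ denotes nilpotent singular support~\cite{AG}, imposed on $\gr\, M$ in the filtered case.

\begin{thm}[Theorem~\ref{thm:family}]\label{intro:1}
For every smooth quotient stack $\X$, there are equivalences
\begin{align*}
\Ind \LL_\hbar(\X)|_1&\simeq\Ind\cD(\X), &
\Ind \LL_\hbar(\X)|_{B\Gm}&\simeq\Ind\LL^{\gr}(\Omega_\X),\\
\Ind \LL_{\hbar,\cN}(\X)|_1&\simeq\Dmod(\X), &
\Ind \LL_{\hbar,\cN}(\X)|_{B\Gm}&\simeq\Ind\LL_\cN^{\gr}(\Omega_\X).
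\end{align*}
\end{thm}

The left column says that the weight conditions are weak enough to retain every D-module. The right column says that they are strong enough to make the obstruction to quantization nilpotent. Hodge theory provides canonical objects of $\LL_\hbar(\X)$:

\begin{thm}[Theorem~\ref{thm:hodge}]\label{intro:2}
For every mixed Hodge module $M$ on $\X$, the associated graded of its Hodge filtration lies in $\LL(\Omega_\X)$.
\end{thm}

This categorifies the Newton polytope bounds for motivic Chern classes in~\cite{FRW,KW}, and it rests on the same kind of computation with logarithmic forms.

\subsection{Semiorthogonal decompositions and K-theory}
Suppose that $\Omega_\X$ has a $\Theta$-stratification given by numerical data, and that its centers and its semistable locus have good moduli spaces (Assumption~\ref{assum}). This holds if $\X$ has a good moduli space. By~\cite{T}, there is then a semiorthogonal decomposition $\LL(\Omega_\X)=\langle \T_m,\dots,\T_0\rangle$ into \textit{quasi-BPS categories}, which are limit categories of the centers and of the semistable locus.

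\begin{thm}[Theorem~\ref{thm:K}]\label{intro:3}
In this situation $\Ind\LL_\hbar(\X)|_0\simeq\Ind\LL(\Omega_\X)$, and the above decomposition deforms to a semiorthogonal decomposition
\[
\cD(\X)=\langle \T_m^{\dR},\dots,\T_0^{\dR}\rangle .
\]
The categories $\T_k^{\dR}$ and $\T_k$ have equivalent algebraic K-theory spectra and equivalent topological K-theory spectra. In particular,
\[
K(\cD(\X))\simeq K(\LL(\Omega_\X)),\qquad K^{\mathrm{top}}(\cD(\X))\simeq K^{\mathrm{top}}(\LL(\Omega_\X)).
\]
\end{thm}

For $\X=\Bun_G(\chi)$, we define $\IndL_\hbar(\X)$, $\IndL_{\hbar,\cN}(\X)$ and $\Dmod^{\mathrm{ren}}(\X)$ as the limits of $\Ind\LL_\hbar(\U)$, $\Ind\LL_{\hbar,\cN}(\U)$ and $\Ind\cD(\U)$ over quasi-compact open substacks $\U$. Let $\cD_!(\X)$ be the category of compact objects of $\Dmod^{\mathrm{ren}}(\X)$.

\begin{thm}[Theorem~\ref{thm:bun}]\label{intro:4}
Let $\chi\in\pi_1(G)$ and $\X=\Bun_G(\chi)$. Then
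\[
\IndL_{\hbar,\cN}(\X)|_1\simeq\Dmod(\Bun_G(\chi)),\qquad
\IndL_{\hbar,\cN}(\X)|_0\simeq\IndL_\cN(\Hig_G(\chi)).
\]
Similarly, $\IndL_\hbar(\X)$ has fibers $\Dmod^{\mathrm{ren}}(\X)$ and $\IndL(\Hig_G(\chi))$. The decomposition of $\LL(\Hig_G(\chi))$ into quasi-BPS categories deforms to one of $\cD_!(\X)$, and
\[
K(\cD_!(\Bun_G(\chi)))\simeq K(\LL(\Hig_G(\chi))).
\]
The same holds for $K^{\mathrm{top}}$.
\end{thm}

The proof shows that the functors $j_!$ of~\cite{PT,T} are the classical limits of the functors $j_!$ of Drinfeld--Gaitsgory~\cite{DG2}. Microlocal decompositions of categories of D-modules were constructed earlier by McGerty--Nevins~\cite{MN}; the new point here is the comparison with quasi-BPS categories. All four theorems extend to D-modules twisted by a $\mathbb{Q}$-line bundle (Remark~\ref{rmk:twist}), which accounts for the weights $w$ in~\eqref{eq:DGL}.

We do not prove that the geometric Langlands equivalence extends over $\Theta$, so we make no claim about~\eqref{eq:DGL} itself. The prediction of~\cite{PT} on periodic cyclic homology is not treated either.

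\subsection{A toy example and the method}
Let $\X=B\Gm$. The part of $\cF(\X)$ of weight $w$ consists of graded dg-modules over $\C[\hbar,\iota]$, with $d\iota=w\hbar$. For $w\neq0$ they are all $\hbar$-torsion, so $K_0(\cD(\X))=\mathbb{Z}$. In contrast, every weight contributes to $K_0(\Coh(\Omega_\X))$. The limit category is the part of weight zero. By Koszul duality, the part of $\Coh(\Omega_\X)$ of weight $w$ is $\Perf\C[u]$ with $\deg u=2$, and the obstruction to quantizing an object is multiplication by $wu$.

In general, Koszul duality identifies $\Coh^{\gr}(\Omega_\X)$ with graded sheaves on the stack of pairs $(x,a)$, where $a$ is an infinitesimal automorphism of $x\in\X$. This description is familiar from the work of Ben-Zvi--Nadler~\cite{BN} and Chen~\cite{Ch} on loop spaces. The obstruction becomes the action of $a$ on fibers, and we show that the weight conditions force it to be nilpotent. This gives the special fiber. For the generic fiber, we build generators from relative logarithmic de Rham complexes, using the functorial toroidalization of~\cite{ATW}. For K-theory we apply d\'evissage twice to the same category $\cF(\X)$, once for its standard t-structure and once for a Koszul dual one.

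\subsection{Organization of the paper}
Section~\ref{sec:prelim} recalls limit categories and filtered D-modules, and proves a lifting lemma for t-structures. Section~\ref{sec:special} studies the obstruction to quantization. Section~\ref{sec:generic} constructs generators and proves Theorems~\ref{intro:1} and~\ref{intro:2}. Section~\ref{sec:K} proves Theorem~\ref{intro:3}. Section~\ref{sec:ex} treats $\Bun_G$ and actions with finitely many orbits.

\subsection{Notation and conventions}
We work over $\C$. Categories of complexes are dg-categories, and functors between them are derived. D-modules are right D-modules. A set of objects \textit{generates} a small category if no proper thick subcategory contains it. In a semiorthogonal decomposition there are no maps from right to left.

In Sections~\ref{sec:prelim}--\ref{sec:K} we write $\X=Y/G$, with $Y$ smooth and quasi-projective. After embedding the group in $\mathrm{GL}_n$, we may assume that $G$ is connected and reductive. For $a\in\fg$, we denote by $L_a$ its action on an equivariant sheaf and by $a_Y$ the vector field by which it acts on $\cO_Y$.

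Three gradings occur. \textit{Degree} is cohomological. \textit{Order} is the grading coming from a filtration, with twists $M(n)_k=M_{k+n}$. \textit{Weight} refers to a subtorus of $G$.

\section{Limit categories and filtered D-modules}\label{sec:prelim}

\subsection{Limit categories of cotangent stacks}
The stack $\Omega_\X$ is the quotient by $G$ of the derived zero locus of the moment map $T^*Y\to\fg^\vee$. An object of $\Coh(\Omega_\X)$ is an equivariant dg-module over the Koszul algebra $\cO_{T^*Y}\otimes\Lambda\fg$, with $d(a)=a_Y$, which is perfect over $\cO_{T^*Y}$.

Let $\lambda\colon\Gm\to G$ be a cocharacter fixing $y\in Y$, and let $m_1,\dots,m_n$ be the $\lambda$-weights of $T_y^*Y$. Put
\[
J(y,\lambda):=\Big[\sum_{m_k<0}m_k,\ \sum_{m_k>0}m_k\Big].
\]

\begin{defn}
The limit category $\LL=\LL(\Omega_\X)$ consists of those $E\in\Coh(\Omega_\X)$ such that, for every $\lambda$ and every $\lambda$-fixed point $(y,\xi)\in T^*Y$, the derived fiber of $E$ at $(y,\xi)$, taken over $\cO_{T^*Y}$, has weights in $J(y,\lambda)$.
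\end{defn}

This is the category $\LL(\Omega_\X)_\delta$ of~\cite{PT} and~\cite[Definition~3.4]{T} for $\delta=\omega_\X^{1/2}$. To see this, use the regularization $\fg^\vee[-1]/\Gm\to\Omega_\X$ obtained by base change from $B\Gm\to T^*Y/G$. The terms involving $\fg$ then cancel.

We abbreviate $\cC=\Coh^{\gr}(\Omega_\X)$. For $E\in\cC$, let $\DR(E)=E\otimes_{\cO_{T^*Y}}\cO_Y$ be its restriction to the zero section. We say that $F\in\Perf(Y/G)$ \textit{satisfies} (W) if $F|_y$ has weights in $J(y,\lambda)$ for all pairs $(y,\lambda)$ as above. This condition defines a thick subcategory.

\begin{lemma}\label{lem:W}
\textup{(i)} An object $E\in\cC$ lies in $\LL^{\gr}$ if and only if $\DR(E)$ satisfies \textup{(W)}.

\textup{(ii)} Push-forward along an equivariant projective morphism $\pi\colon Y'\to Y$ of smooth varieties preserves \textup{(W)}.
\end{lemma}
\begin{proof}
(i) Restrict $E$ to the $\lambda$-fixed subspace of $T_y^*Y$. Each weight summand has closed conic support, so it vanishes as soon as its fiber at the origin does.

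(ii) Fix $\lambda$, and factor $\pi$ equivariantly as a closed immersion into $\mathbb{P}^r\times Y$ followed by the projection. For a closed immersion with normal bundle $N$, the fiber of the push-forward of $F$ is an iterated extension of the complexes $F|_y\otimes\Lambda^pN_y^\vee[p]$, and the claim follows. For the projection, use~\cite[Lemma~5.11]{PT}: if $A$ is an interval and a complex on $\mathbb{P}^r$ has weights in $J(x,\lambda)+A$ at each fixed point $x$, then its cohomology has weights in $A$.
\end{proof}

\subsection{Filtered D-modules}
Let $\cR=\bigoplus_k F_kD_Y\cdot\hbar^k$ be the Rees algebra, and regard $T_Y$ as a subsheaf of $\cR_1$. We use the Rees version of the model of~\cite{BL} and~\cite[\S7.6]{BD}.

\begin{defn}
An \textit{equivariant complex} is a complex $(M,d)$ of weakly $G$-equivariant graded quasi-coherent right $\cR$-modules, together with $\cR$-linear operators $\iota_a$ of degree $-1$ and order $1$. They are required to be linear and $G$-equivariant in $a\in\fg$, and to satisfy
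\begin{equation}\label{eq:h}
\iota_a^2=0,\qquad [d,\iota_a](m)=\hbar L_am+m\cdot a_Y .
\end{equation}
The category $\cF=\cF(\X)$ consists of the objects with bounded coherent cohomology in the derived category of equivariant complexes.
\end{defn}

Setting $\hbar=1$ in this definition gives $\cD=\cD(\X)$ by \textit{loc.\ cit.}, and setting $\hbar=0$ gives $\cC$. We obtain a functor $\un\colon\cF\to\cD$ and an adjoint pair $i^*\colon\cF\rightleftarrows\cC\colon i_*$. The functor $\gr$ is $i^*$ followed by forgetting the grading.

The forgetful functor from equivariant complexes to complexes of graded equivariant $\cO_Y$-modules has an exact left adjoint $V\mapsto\Lambda\fg\otimes V\otimes_{\cO_Y}\cR$. Its values, which we call free, have no $\hbar$-torsion. For $E\in\cC$, let $P\to i_*E$ be the counit of this adjunction and let $N$ be its kernel. Then $i^*i_*E$ is the cone of the middle map in the exact sequence
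\begin{equation}\label{eq:four}
0\to E(-1)\xrightarrow{\hbar}N/\hbar N\to P/\hbar P\to E\to0 .
\end{equation}
So we have functorial distinguished triangles
\begin{gather}
M(-1)\xrightarrow{\hbar}M\to i_*i^*M,\label{eq:T1}\\
E(-1)[1]\to i^*i_*E\to E\xrightarrow{\ o_E\ }E(-1)[2],\label{eq:T2}
\end{gather}
where the \textit{obstruction} $o_E$ is the class of~\eqref{eq:four}. In particular $i_*\LL^{\gr}\subset\LL_\hbar$. For $M,M'\in\cF$ we have
\begin{align}
\RHom(\un\, M,\un\, M')&=\varinjlim\nolimits_n\RHom(M,M'(n)),\label{eq:gen}\\
\RHom(M,M')&=\varprojlim\nolimits_n\RHom(M,M'/\hbar^n),\label{eq:complete}
\end{align}
where $M'/\hbar^n$ denotes a cone. The first formula holds because $M$ has a bounded above resolution by finitely generated free complexes. The second holds because the orders of $M'$ are bounded below. By~\eqref{eq:T1}, the tower in~\eqref{eq:complete} has successive fibers $\RHom(i^*M,i^*M'(-n))$.

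The standard t-structure on $\cF$ has a noetherian heart, formed by the coherent modules on which $\hbar L_am+m\cdot a_Y=0$. The objects of this heart killed by $\hbar$ form the standard heart of $\cC$. Equivariant coherent D-modules have equivariant good filtrations. Hence~\eqref{eq:gen} shows that $\cD=\cF/\cF^{\mathrm{tors}}$, where $\cF^{\mathrm{tors}}$ consists of the objects with $\hbar$-torsion cohomology.

The category $\cF$ does not depend on the presentation of $\X$. Indeed, pull-back to a refinement of the presentation is an equivalence on hearts and modulo $\hbar$, and it is fully faithful by~\eqref{eq:complete}.

Finally, let $\pi\colon Y'\to Y$ be equivariant and projective. The filtered direct image $\pi_+M$ of~\cite{La} is the push-forward of the Spencer complex of $M\otimes_{\cO_{Y'}[\hbar]}\pi^*\cR$. It is an equivariant complex with contractions $\iota_a-a_{Y'}\wedge(-)$. Tensoring with $\cO_Y$ over $\cR$ gives $\DR(i^*\pi_+M)\cong\pi_*\DR(i^*M)$. By Lemma~\ref{lem:W},
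\begin{equation}\label{eq:push}
\pi_+\LL_\hbar(Y'/G)\subset\LL_\hbar(Y/G).
\end{equation}

\subsection{Lifting t-structures}
We write a t-structure as a pair $(\mathcal{P},\mathcal{Q})=(\cC^{\le0},\cC^{\ge1})$. A semiorthogonal decomposition $\langle\mathcal{Q},\mathcal{P}\rangle$ is a special case.

\begin{lemma}\label{lem:lift}
Let $(\mathcal{P},\mathcal{Q})$ be a t-structure on $\cC$ with $\mathcal{Q}(-1)[1]\subset\mathcal{Q}$. Then the preimages of $\mathcal{P}$ and $\mathcal{Q}$ under $i^*$ form a t-structure on $\cF$.
\end{lemma}
\begin{proof}
We have $\mathcal{Q}(-n)\subset\mathcal{Q}$ for $n\ge0$. So if $i^*M\in\mathcal{P}$ and $i^*M'\in\mathcal{Q}$, then $\RHom(M,M')$ lies in positive degrees by~\eqref{eq:complete}.

It remains to truncate an object $M_0\in\cF$. Given $M_n$, let $P_n\to i^*M_n\to Q_n$ be the truncation triangle, and let $M_{n+1}$ be the fiber of the adjoint map $M_n\to i_*Q_n$. Apply the octahedral axiom to $i^*M_n\to i^*i_*Q_n\to Q_n$. With~\eqref{eq:T2} it gives a triangle
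\[
i^*M_{n+1}\to P_n\to Q_n(-1)[1],
\]
whose second map is zero by hypothesis. Hence $i^*M_{n+1}\cong P_n\oplus Q_n(-1)$. It follows that $P_{n+1}\to P_n$ is an isomorphism and that $Q_n\cong Q_0(-n)$.

The orders of $Q_0$ are bounded below, so the tower $(M_n)$ is eventually constant in each order. Let $M_\infty$ be its homotopy limit among all equivariant complexes. Taking the part of a given order commutes with homotopy limits, since this functor has an exact left adjoint. Thus the orders of $M_\infty$ are bounded below. In each fixed order, both maps $i^*M_\infty\to i^*M_n\to P_0$ are isomorphisms for large $n$. So $i^*M_\infty\cong P_0$, compatibly with the maps to $i^*M_0$.

By~\eqref{eq:T1}, the module $\cH^k(M_\infty)/\hbar\cH^k(M_\infty)$ embeds in $\cH^k(P_0)$. The graded Nakayama lemma now gives $M_\infty\in\cF$. The cone of $M_\infty\to M_0$ reduces to $Q_0$, as required.
\end{proof}

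\section{The obstruction to quantization}\label{sec:special}
In this section we compute $o_E$ by Koszul duality, and we show that it is nilpotent on the limit category.

\subsection{The Cartan complex}
Let $(e_k)$ be a basis of $\fg$, with dual basis $(u^k)$. For a bounded equivariant complex $M$, put
\[
\sC(M)=M\otimes_{\cO_Y}\Lambda^\bullet T_Y\otimes\C[\fg],\qquad
\partial=d+d_{\mathrm{Sp}}+\sum_ku^k\big(\iota_{e_k}-(e_k)_Y\wedge(-)\big),
\]
where $d_{\mathrm{Sp}}$ is the Spencer differential. Here $T_Y$ has degree $-1$ and order $1$, while $u^k$ has degree $2$ and order $-1$. For a vector field $v$, Cartan's formula reads
\[
[d_{\mathrm{Sp}},v\wedge(-)](m\otimes\eta)=mv\otimes\eta-\hbar\, m\otimes[v,\eta].
\]
Together with~\eqref{eq:h} it gives
\begin{equation}\label{eq:curv}
\partial^2=\hbar\kappa,\qquad \kappa:=\sum_ku^kL_{e_k}.
\end{equation}
We may let $L_{e_k}$ act on all three factors, since $\kappa$ kills $\C[\fg]$.

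For $E\in\cC$ we thus have $\partial^2=0$. Regrade $\sC(E)$ by placing an element of degree $p$ and order $k$ in degree $p+2k$. Let $\mathfrak{I}\subset Y\times\fg$ be the derived zero locus of the section $(y,a)\mapsto a_Y(y)$ of $T_Y$, and let $I$ be its classical truncation. Contraction with $1$-forms makes $\sC(E)$ a dg-module over the Koszul algebra of $\mathfrak{I}$. Linear Koszul duality~\cite{MR} states that
\begin{equation}\label{eq:koszul}
\sC\colon\cC\xrightarrow{\ \sim\ }\Coh^{\gr}(\mathfrak{I}/G)
\end{equation}
is an equivalence. Equivalently, by~\cite{Is,Hi} both sides are the category of graded matrix factorizations of $\langle\xi,a_Y(y)\rangle$ on $(T^*Y\times\fg)/G$, and~\eqref{eq:koszul} is the composite of these two identifications.

We call the t-structure on $\cC$ transported by~\eqref{eq:koszul} the \textit{Koszul t-structure}. It is bounded, and its heart consists of the graded $G$-equivariant coherent sheaves on $I$. The functor $(-1)[2]$ is t-exact. On such a sheaf $\kappa$ is $\cO_I$-linear. It acts on the fiber at $(y,a)$ as the element $a$ of the Lie algebra of the stabilizer of $(y,a)$.

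\begin{lemma}\label{lem:obs}
Up to sign, $o_E$ induces $\kappa$ on the cohomology sheaves of $\sC(E)$.
\end{lemma}
\begin{proof}
Apply $\sC$ to~\eqref{eq:four} and compute the double connecting map. Lift a local cycle $z$ of $\sC(E)$ to $\tilde z\in\sC(P)$. Then $\partial\tilde z$ lies in $\sC(N)$, and its differential is $\hbar\kappa\tilde z$ by~\eqref{eq:curv}. This is the image of $\kappa z$ in $\sC(N/\hbar N)$.
\end{proof}

Let $\cC^{\nil}\subset\cC$ be the thick subcategory of those $E$ for which $\kappa$ is nilpotent on the cohomology of $\sC(E)$. It inherits the Koszul t-structure.

\begin{prop}\label{prop:heart}
\textup{(i)} Every $E\in\cC^{\nil}$ lies in the thick subcategory generated by the twists of $i^*i_*E$.

\textup{(ii)} There is a bounded t-structure on $\cF$ for which $i^*$ is t-exact with respect to the Koszul t-structure. The functor $i^*$ identifies its heart with the category of sheaves on which $\kappa=0$.

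In particular, $\cC^{\nil}$ is the thick subcategory generated by $i^*\cF$.
\end{prop}
\begin{proof}
(i) By Lemma~\ref{lem:obs}, some iterate of $o_E$ is zero on cohomology. Since $E$ is bounded, a further iterate is zero. The fiber of this iterate contains $E$ as a summand. By~\eqref{eq:T2}, it is an iterated extension of shifted twists of $i^*i_*E$.

(ii) We have $\cC^{\ge1}(-1)[1]=\cC^{\ge2}$, so Lemma~\ref{lem:lift} provides the t-structure. It is bounded because the Koszul t-structure is. If $M,M'$ lie in its heart, then $M'(-1)$ is concentrated in degree $2$, so~\eqref{eq:T1} gives $\Hom(M,M')=\Hom(i^*M,i^*M')$. For $E=i^*M$, the counit $i^*i_*E\to E$ splits, so $o_E=0$ and $\kappa=0$. Conversely, let $E$ be a sheaf with $\kappa=0$. Then~\eqref{eq:T2} gives $E=\cH^0(i^*i_*E)=i^*\cH^0(i_*E)$.
\end{proof}

\subsection{Nilpotence on the limit category}

\begin{prop}\label{prop:nil}
We have $\LL^{\gr}\subset\cC^{\nil}$.
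\end{prop}
\begin{proof}
Let $E\in\LL^{\gr}$, and regard $F=\sC(E)$ as a perfect complex on $Y\times\fg$. An endomorphism of a coherent sheaf on a scheme of finite type is nilpotent if it is nilpotent on every closed fiber. So we fix $x=(y,a)\in I$, and show that $a$ acts nilpotently on $\cH^j(F)\otimes\C(x)$ for all $j$.

Write $a=a_s+a_n$ for the Jordan decomposition in the Lie algebra of the stabilizer $G_y$. Let $S\subset G_y$ be the smallest torus whose Lie algebra contains $a_s$. No nontrivial character of $S$ has differential vanishing on $a_s$. Hence $S$ fixes $x$, and $a$ acts invertibly on the sums of nontrivial $S$-weight spaces of $\fg$ and of $T_yY$. The element $a_n$ acts nilpotently in every algebraic representation of $G_x$. It therefore suffices to prove that $S$ acts trivially on $\cH^j(F)\otimes\C(x)$.

Put $\mathfrak{l}=\fg^S$ and $F'=F|_{Y\times\mathfrak{l}}$. As $\mathrm{ad}(a)$ is invertible on $\fg/\mathfrak{l}$, the action map $G\times Y\times\mathfrak{l}\to Y\times\fg$ is smooth at $(1,x)$. Since $F$ is $G$-equivariant, near $x$ the sheaf $\cH^j(F')$ is the ordinary restriction of $\cH^j(F)$. It is thus a sheaf on $I'=I\cap(Y\times\mathfrak{l})$.

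Let $N$ be the normal bundle of $Z=Y^S\times\mathfrak{l}$ in $Y\times\mathfrak{l}$. The nontrivial $S$-weight spaces of $T_xI'$ form the kernel of $a$ on $N_x$, which is zero. So $S$ acts trivially on the formal neighborhood of $x$ in $I'$, and $I'\subset Z$ scheme-theoretically near $x$. Consequently the stalks $\cH^j(F')_x$ are $\cO_{Z,x}$-modules graded by $S$-weights, and there is a spectral sequence
\[
E_2^{-p,j}=\cH^j(F')_x\otimes\Lambda^pN^\vee\ \Longrightarrow\ \cH^{j-p}(F'|_Z)_x .
\]

We may assume that these stalks are not all zero. Let $\lambda$ be a cocharacter of $S$ with no zero weight on $N_x$. Let $b$ be the largest $\lambda$-weight occurring in the stalks $\cH^j(F')_x$, and let $\eta$ be the right endpoint of $J(y,\lambda)$. Then $\eta$ is the largest weight of $\Lambda^\bullet N_x^\vee$, and it occurs in $\Lambda^pN_x^\vee$ for exactly one $p$. So the part of weight $b+\eta$ of the $E_2$-page is nonzero and lies in one column. It survives, and by Nakayama's lemma $b+\eta$ is a weight of the derived fiber $F|_x$.

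The complex $F$ is equivariant for the scaling of $\fg$. As in Lemma~\ref{lem:W}~(i), it follows that $b+\eta$ is a weight of $F|_{(y,0)}$. Up to regrading this fiber is $\DR(E)|_y$, so $b\le0$. Applying the same argument to $\lambda^{-1}$, we find that $\lambda$ acts trivially on the stalks. Such cocharacters generate $S$, which proves the proposition.
\end{proof}

\section{The degeneration of the category of D-modules}\label{sec:generic}
In this section we construct enough objects of $\LL_\hbar$ to generate $\cD$, and we prove Theorems~\ref{intro:1} and~\ref{intro:2}.

\subsection{Toroidal models}
We use the following case of~\cite[Theorems~1.2.12 and~1.2.14]{ATW}. Let $Z\to B$ be a flat, generically smooth morphism of varieties, with $B$ smooth. Then there are blow-ups $B'\to B$ and $Z'\to Z\times_BB'$, with toroidal logarithmic structures on $B'$ and $Z'$, such that $Z'\to B'$ is logarithmically smooth. Once $B'$ is chosen, the formation of $Z'$ commutes with smooth morphisms to $Z$. Applying this to the two maps $G\times Z\to Z$, we see that an action of $G$ on $Z$ over $B$ lifts to $Z'$.

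\begin{lemma}\label{lem:model}
Let $Z\subset Y$ be a nonempty invariant closed subset. There are a nonempty smooth invariant open subset $V\subset Z$ and a diagram $Y\xleftarrow{\pi}Y'\xrightarrow{f}B$ with the following properties.
\begin{enumerate}
\item $Y'$ is a smooth $G$-variety with an invariant normal crossing divisor $D$. The map $\pi$ is equivariant and projective, with image in $Z$. The map $f$ is invariant, and $(Y',D)$ is logarithmically smooth over $B$.
\item $V'=\pi^{-1}(V)$ is disjoint from $D$ and is a finite \'etale cover of $V$. Its image $B^\circ=f(V')$ is a smooth affine open subset of $B$. We have $V'\cong(G\times B^\circ)/H$ for a smooth subgroup scheme $H\subset G\times B^\circ$ with connected fibers.
\end{enumerate}
\end{lemma}
\begin{proof}
By Rosenlicht's theorem, some smooth irreducible invariant open subset $V\subset Z$ has a geometric quotient $V\to Q$. After shrinking $Q$, this map has a section over a connected finite \'etale cover $B^\circ\to Q$, with $B^\circ$ smooth and affine. Shrinking again, the stabilizer of the section is smooth over $B^\circ$, with finite \'etale group of components. Let $H$ be its identity component, and put $V'=(G\times B^\circ)/H$.

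Let $Z_1$ be the normalization of $\overline{V}$ in $V'$, and let $B_1$ be a smooth projective compactification of $B^\circ$. Let $Z_2\subset Z_1\times B_1$ be the closure of the graph of $V'\to B^\circ$. By flattening and resolution of singularities, we may blow up $B_1$, and replace $Z_2$ by its strict transform, so that $Z_2\to B_1$ is flat with smooth base. All these steps are equivariant.

The theorem quoted above now gives an equivariant logarithmically smooth model $Z_3\to B$. A logarithmic blow-up $Y'\to Z_3$ makes it smooth with normal crossing boundary~\cite{Ni}. This blow-up is logarithmically \'etale. It is equivariant because a connected group preserves every monomial ideal.

Finally, the boundary and the modified locus meet $V'$ in a proper invariant closed subset. Such a subset is pulled back from $B^\circ$, so we can remove it by shrinking $Q$.
\end{proof}

\subsection{Generators}

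\begin{prop}\label{prop:generate}
The objects $\un\, M$ with $M\in\LL_\hbar$ generate $\cD$.
\end{prop}
\begin{proof}
Let $\cT$ be the thick subcategory that they generate. For an invariant closed subset $Z\subset Y$, let $\cD_Z\subset\cD$ consist of the objects supported on $Z$. We prove $\cD_Z\subset\cT$ by noetherian induction on $Z$. Take the data of Lemma~\ref{lem:model}. By induction $\cD_{Z\setminus V}\subset\cT$, and by Kashiwara's equivalence $\cD_Z/\cD_{Z\setminus V}\simeq\cD(V/G)$. It is therefore enough to find an object of $\cT\cap\cD_Z$ whose image generates $\cD(V/G)$.

Since $H$ has connected fibers, every strongly equivariant coherent D-module on $V'$ is pulled back from $B^\circ$. The ring $D_{B^\circ}$ has finite global dimension, so the pull-back $f^!D_{B^\circ}$ generates $\cD(V'/G)$. Every object of $\cD(V/G)$ is a summand of the direct image of its pull-back to $V'$. Hence the direct image of $f^!D_{B^\circ}$ generates $\cD(V/G)$. By~\eqref{eq:push}, it remains to extend $f^!D_{B^\circ}$ to an object of $\LL_\hbar(Y'/G)$.

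Let $\Omega^\bullet_f$ be the relative logarithmic de Rham complex of $f$. The sheaf $\Omega_f^1$ is a locally free quotient of $\Omega^1_{Y'}(\log D)$. Consider the induced complex of Rees modules
\[
M=\big(\cR_{Y'}\to\Omega_f^1\otimes\cR_{Y'}(1)\to\Omega_f^2\otimes\cR_{Y'}(2)\to\cdots\big).
\]
Since $D$ and $f$ are invariant, each $a_{Y'}$ is a section of $(\Omega_f^1)^\vee$. Contraction with it defines $\iota_a$, and~\eqref{eq:h} is Cartan's formula. So $M\in\cF(Y'/G)$. Over $V'$, the complex $\un\, M$ is the usual resolution of $f^!D_{B^\circ}$, up to shift.

Up to twists, $\DR(i^*M)$ is $\bigoplus_p\Omega_f^p[-p]$. Let $y\in Y'$ be fixed by $\lambda$. Choose formal coordinates $x_k$ of weights $m_k$ such that $D=\{x_1\cdots x_r=0\}$. The form $dx_k/x_k$ has weight zero, so the nonzero weights of $\Omega^1_f|_y$ are among $m_{r+1},\dots,m_n$, counted with multiplicity. Each weight of $\Omega_f^p|_y$ is then the sum of a subset of the $m_k$, and so lies in $J(y,\lambda)$. By Lemma~\ref{lem:W}, we have $M\in\LL_\hbar(Y'/G)$.
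\end{proof}

\subsection{The two fibers}

\begin{thm}\label{thm:family}
The functors $\un$ and $i^*$ induce the four equivalences of Theorem~\ref{intro:1}.
\end{thm}
\begin{proof}
The maps $1\colon\mathrm{pt}\to\Theta$ and $B\Gm\to\Theta$ are affine. So each base change of $\Ind\LL_\hbar$ is the category of modules in it over an algebra, namely $\C[\hbar^{\pm1}]$ or $\C[\hbar]/\hbar$. It is compactly generated by the free modules on objects of $\LL_\hbar$. The morphism complexes between these generators are
\[
\varinjlim\RHom(M,M'(n))\qquad\text{and}\qquad\RHom(M,M'/\hbar)
\]
respectively. By~\eqref{eq:gen} and~\eqref{eq:T1}, the induced functors to $\Ind\cD$ and $\Ind\LL^{\gr}$ are fully faithful. The first is essentially surjective by Proposition~\ref{prop:generate}. The second is essentially surjective by Propositions~\ref{prop:nil} and~\ref{prop:heart}~(i), since $i_*\LL^{\gr}\subset\LL_\hbar$.

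For the nilpotent version, write $\C[\fg]^G=\C[p_1,\dots,p_r]$ with $p_k$ homogeneous of polynomial degree $d_k$. Let $W$ be the Weil algebra of $\fg$ over $\C[\hbar]$, with $d\theta=u-\frac{\hbar}{2}[\theta,\theta]$. The map $M\to W\otimes_{\C[\hbar]}M$ is a quasi-isomorphism of equivariant complexes. So multiplication by $p_k(u)$ gives commuting natural maps $M\to M(-d_k)[2d_k]$.

At $\hbar=0$ these are the operators of~\cite{AG}, whose nilpotence defines nilpotent singular support. They have degree zero for the t-structures of Proposition~\ref{prop:heart}. Hence they are nilpotent on $M$ if and only if they are nilpotent on $i^*M$.

In each of our categories, the objects on which all $p_k$ are nilpotent form the thick subcategory generated by the Koszul objects $M/(p_1,\dots,p_r)$, where $M$ runs over any set of generators. The first paragraph therefore shows that $\Ind\LL_{\hbar,\cN}$ has fibers $\Ind\LL_\cN^{\gr}$ and $\Ind\cD_\cN$. Here $\cD_\cN\subset\cD$ is the subcategory on which the classes $p_k\in H^*(BG)$ act nilpotently.

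It remains to identify $\cD_\cN$ with the compact objects of $\Dmod(\X)$. By~\cite{DG1}, this category is compactly generated by D-modules induced from coherent sheaves. So a compact object is coherent and has bounded self-Ext groups, and it lies in $\cD_\cN$. Conversely, let $\rho\colon Y\to\X$ be the atlas. Since $G$ is connected, base change from $BG$ gives $N/(p_1,\dots,p_r)\cong\rho_*\rho^!N$ up to shift, for every $N\in\Dmod(\X)$. Hence, for $M\in\cD$,
\[
\RHom(M/(p_1,\dots,p_r),N)\cong\RHom(\rho^!M,\rho^!N)
\]
up to shift. The right-hand side commutes with direct sums in $N$, so the generators of $\cD_\cN$ are compact.
\end{proof}

\begin{remark}\label{rmk:twist}
Let $c=\mathcal{L}^{1/n}$ be a $\mathbb{Q}$-line bundle on $\X$. The gerbe $\widetilde\X$ of $n$-th roots of $\mathcal{L}$ is again a smooth quotient stack, and it carries a tautological root $\mathcal{K}$. All our categories and functors on $\widetilde\X$ split according to the characters of $\mu_n$. Consider the summands on which $\mu_n$ acts as on $\mathcal{K}^{-1}$. Tensoring with $\mathcal{K}$ identifies this summand of $\cD(\widetilde\X)$ with $c$-twisted D-modules on $\X$. It identifies this summand of $\LL(\Omega_{\widetilde\X})$ with $\LL(\Omega_\X)_\delta$ for $\delta=\omega_\X^{1/2}\otimes c$. The results that we quote below from~\cite{BPT,T} hold for every $\delta$. So all statements of this paper have $c$-twisted versions, with the same proofs.
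\end{remark}

\subsection{Mixed Hodge modules}
A mixed Hodge module on $\X$ is a $G$-equivariant mixed Hodge module on $Y$ in the sense of~\cite{Sa}. Taking the Rees module of the Hodge filtration is an exact functor to the standard heart of $\cF$, and we omit it from the notation.

\begin{thm}\label{thm:hodge}
Every mixed Hodge module $M$ on $\X$ lies in $\LL_\hbar(\X)$.
\end{thm}
\begin{proof}
We use induction on the dimension of the support $Z$ of $M$, and we may assume that $M$ is simple. Then $M$ is the intermediate extension of a polarizable variation of Hodge structure $\mathcal{V}$ on a smooth dense invariant open subset $V\subset Z$. Choose an equivariant projective resolution $\pi\colon Y'\to Z\subset Y$ which is an isomorphism over $V$, and such that $D=Y'\setminus V$ is a normal crossing divisor. Let $j\colon V\to Y'$ be the inclusion.

We first show that $j_*\mathcal{V}\in\LL_\hbar(Y'/G)$. Let $\overline{\mathcal{V}}$ be Deligne's extension whose residues have eigenvalues in $[0,1)$. Its Hodge filtration is by subbundles. By~\cite[\S3.11]{Sa}, the inclusion of $\Omega^\bullet_{Y'}(\log D)\otimes\overline{\mathcal{V}}$ in the de Rham complex of $j_*\mathcal{V}$ is a filtered quasi-isomorphism, up to the usual shifts. This inclusion is equivariant. So it suffices to check (W) for each bundle $\Omega^p_{Y'}(\log D)\otimes\overline{\mathcal{V}}$.

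Take $y$, $\lambda$ and coordinates $x_k$ as in the proof of Proposition~\ref{prop:generate}. The infinitesimal action of $\lambda$ on $\overline{\mathcal{V}}$ is covariant differentiation along $\sum m_kx_k\partial/\partial x_k$. On the fiber at $y$, it equals $\sum_{k\le r}m_k\mathrm{Res}_k$. The residues commute, so every weight of $(\Omega^p_{Y'}(\log D)\otimes\overline{\mathcal{V}})|_y$ has the form $\sum t_km_k$. Here $t_k\in[0,1)$ for $k\le r$, and $t_k\in\{0,1\}$ for $k>r$. Such a number lies in $J(y,\lambda)$.

By~\eqref{eq:push}, we have $\pi_+j_*\mathcal{V}\in\LL_\hbar(\X)$. By Saito's strictness theorem for projective direct images, the cohomology objects of this complex are mixed Hodge modules on $\X$. Those in nonzero degrees are supported on $Z\setminus V$. The one in degree zero contains $M$, with quotient supported on $Z\setminus V$. The induction hypothesis now gives $M\in\LL_\hbar(\X)$.
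\end{proof}

\section{Semiorthogonal decompositions and K-theory}\label{sec:K}
In this section we put $\fM=\Omega_\X$ and impose the following condition.

\begin{assum}\label{assum}
The stack $\fM$ has a $\Theta$-stratification defined by numerical data $(\ell,b)$ in the sense of~\cite[Definition~2.3]{T}. Its centers and its semistable locus admit good moduli spaces.
\end{assum}

If $\X$ has a good moduli space, then so does $\fM$, since $\fM\to\X$ is affine. The assumption then holds with $\ell=0$ and a norm $b$ pulled back from $BG$.

Let $\fS_0=\fZ_0$ be the semistable locus. Let $\fS_1,\dots,\fS_m$ be the connected components of the other strata, with centers $\fZ_k$. We list them in any order for which each $\fM_k=\fS_0\cup\dots\cup\fS_k$ is open.

\subsection{The classical decomposition}
The next proposition collects what we need from~\cite{BPT,T}.

\begin{prop}\label{prop:sod}
There is a finite semiorthogonal decomposition
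\begin{equation}\label{eq:sod}
\Coh(\fM)=\langle\cA_1,\dots,\cA_s\rangle
\end{equation}
with the following properties.
\begin{enumerate}
\item Each component is preserved by scaling by any $t\in\C^*$.
\item Among the components are categories $\T_k\simeq\LL(\fZ_k)_{\delta_k}$, with $\delta_k$ as in~\cite[Theorem~1.1]{T}, such that $\LL=\langle\T_m,\dots,\T_0\rangle$.
\item For each $k$, some consecutive components generate a subcategory $\cW_k$ on which restriction to $\fM_k$ is an equivalence onto $\Coh(\fM_k)$. This equivalence carries these components to those of the decomposition for $\fM_k$. The other components restrict to zero.
\end{enumerate}
\end{prop}
\begin{proof}
Each $\fZ_k$ is quasi-smooth and symmetric and has a good moduli space. So the main theorem of~\cite{BPT}, recalled in~\cite[Theorem~3.11]{T}, gives
\begin{equation}\label{eq:BPT}
\Coh(\fZ_k)=\big\langle\LL(\fZ_k)_{\delta_k}^\perp,\ \LL(\fZ_k)_{\delta_k}\big\rangle .
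\end{equation}
This is the required decomposition for $\fM_0$. We now pass from $\fM_{k-1}$ to $\fM_k$.

At a point of $\fZ_k$, the symplectic form identifies $\cH^{-1}(\mathbb{L}_\fM)$ with the Lie algebra of the stabilizer, whose weights are non-negative. So for each integer $e$, the window theorem~\cite[Theorem~3.3.1]{HL} gives
\begin{equation}\label{eq:window}
\Coh(\fM_k)=\big\langle\cA_-,\ \Upsilon\Coh(\fZ_k)_e,\ \cW,\ \cA_+\big\rangle .
\end{equation}
Here $\Upsilon$ is fully faithful on objects of central weight $e$, restriction identifies $\cW$ with $\Coh(\fM_{k-1})$, and the other components are supported on $\fS_k$. Take for $e$ the round-down of the central weight of $\delta_k$. By~\cite[Proposition~4.20 and Theorem~4.22]{T},
\[
\LL(\fM_k)=\big\langle\Upsilon\LL(\fZ_k)_{\delta_k},\ \cW\cap\LL(\fM_k)\big\rangle,\qquad
\cW\cap\LL(\fM_k)\xrightarrow{\sim}\LL(\fM_{k-1}).
\]
These results apply directly to the open substack $\fM'\subset\fM_k$ formed by $\fS_k$ and the strata of smaller slope. They follow for $\fM_k$, because~\eqref{eq:window} commutes with restriction to $\fM'$, and membership in $\LL(\fM_k)$ can be tested on the open cover $\fM'\cup\fM_{k-1}$.

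Now refine the second component of~\eqref{eq:window} by~\eqref{eq:BPT}, and refine $\cW$ by induction. This gives (2) and (3). The scaling group is connected, so it preserves the strata, their centers and all the weight conditions. This gives (1).
\end{proof}

\subsection{Deforming the decomposition}
For a smooth $\Gm$-variety $T$, let $\cA_j(T)\subset\Coh((\fM\times T)/\Gm)$ consist of the objects whose restriction to $\fM\times\{t\}$ lies in $\cA_j$ for every closed point $t$. Thus $\cA_j(\mathrm{pt})=\cA_j^{\gr}$ and $\cA_j(\Gm)=\cA_j$. Put $\cA_{j,\hbar}=\gr^{-1}(\cA_j)\subset\cF$, and let $\cA_j^{\dR}\subset\cD$ be its essential image.

\begin{lemma}\label{lem:sods}
The categories $\cA_j(T)$, $\cA_{j,\hbar}$, $\cA_j^{\dR}$ and $\cA_j^{\gr}\cap\cC^{\nil}$ form semiorthogonal decompositions of $\Coh((\fM\times T)/\Gm)$, $\cF$, $\cD$ and $\cC^{\nil}$ respectively. They are compatible with $i^*$, $i_*$ and $\un$. Moreover, the image of $\cA_j^{\gr}$ generates $\cA_j$.
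\end{lemma}
\begin{proof}
For a smooth variety $T'$, we have $\Coh(\fM\times T')=\Coh(\fM)\otimes\Perf(T')$ by~\cite{DG1}. This category has components $\cA_j\otimes\Perf(T')$. The projections commute with restriction to closed points of $T'$, so membership in a component is a condition on these restrictions. By Proposition~\ref{prop:sod}~(1), the face maps of the simplicial stack $\fM\times T\times\Gm^\bullet$ preserve the components. Smooth descent gives the first decomposition.

The categories $\cA_j^{\gr}$ are stable under twists. So Lemma~\ref{lem:lift}, applied to each coarsening into two terms, gives the decomposition of $\cF$. It is compatible with $i_*$ by~\eqref{eq:T2}. It descends to $\cD$ by~\eqref{eq:gen} and the essential surjectivity of $\un$. The projections commute with $i^*$, so they preserve the thick subcategory $\cC^{\nil}$ generated by $i^*\cF$.

A coherent sheaf on $\fM=(\fM\times\Gm)/\Gm$ extends to $(\fM\times\mathbb{P}^1)/\Gm$. By the projective bundle formula, it therefore lies in the subcategory generated by graded objects. Projecting to $\cA_j$ gives the last assertion.
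\end{proof}

\subsection{Quillen's theorem for stacks}
For a small dg-category $\cT$, let $\bK(\cT)$ be the functor $R\mapsto K(\cT\otimes R)$ on smooth $\C$-algebras, where $K$ is non-connective K-theory. This is a localizing invariant. It determines both $K(\cT)$ and Blanc's topological K-theory $K^{\mathrm{top}}(\cT)$, see~\cite{Bl}.

\begin{thm}\label{thm:K}
Under Assumption~\ref{assum}, the following statements hold.
\begin{enumerate}
\item We have $\LL_\hbar=\langle\T_{m,\hbar},\dots,\T_{0,\hbar}\rangle$ and $\cD=\langle\T_m^{\dR},\dots,\T_0^{\dR}\rangle$. Every object of $\cD$ is isomorphic to $\un\, M$ for some $M\in\LL_\hbar$.
\item The fibers of $\Ind\T_{k,\hbar}$ at $1$ and $0$ are $\Ind\T_k^{\dR}$ and $\Ind\T_k$. Also $\Ind\LL_\hbar|_0\simeq\Ind\LL$.
\item There are equivalences $\bK(\T_k^{\dR})\simeq\bK(\T_k)$, and hence $\bK(\cD)\simeq\bK(\LL)$. On $K_0$, the latter sends $[\un\, M]$ to $[\gr\, M]$ for $M\in\LL_\hbar$.
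\end{enumerate}
\end{thm}
\begin{proof}
(1) The decomposition of $\LL_\hbar$ follows from Lemma~\ref{lem:sods}, since $\gr$ is conservative. If $\cA_j$ is not one of the $\T_k$, then the projection $\cD\to\cA_j^{\dR}$ kills $\un(\LL_\hbar)$. So $\cA_j^{\dR}=0$ by Proposition~\ref{prop:generate}, which gives the decomposition of $\cD$. By~\eqref{eq:gen}, the essential image of $\LL_\hbar$ is closed under cones. It contains each $\T_k^{\dR}$, so it is all of $\cD$.

(2) The first paragraph of the proof of Theorem~\ref{thm:family} applies to $\T_{k,\hbar}$, because $i_*\T_k^{\gr}\subset\T_{k,\hbar}$. Further base change from $B\Gm$ to the point $0$ forgets the grading. The claim follows from the last assertion of Lemma~\ref{lem:sods}.

(3) Write $\T=\T_k$. Apply Lemma~\ref{lem:dev} below to $i_*\colon\cC\to\cF^{\mathrm{tors}}$, with the standard t-structures and the operator $\hbar$. It gives a cofiber sequence $\bK(\cC)\to\bK(\cF)\to\bK(\cD)$. By Lemma~\ref{lem:sods} and additivity, this sequence is a direct sum over the components. So we have a cofiber sequence
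\begin{equation}\label{eq:loc}
\bK(\T^{\gr})\xrightarrow{i_*}\bK(\T_\hbar)\xrightarrow{\un}\bK(\T^{\dR}).
\end{equation}

Next apply Lemma~\ref{lem:dev} to $i^*\colon\cF\to\cC^{\nil}$, with the t-structures of Proposition~\ref{prop:heart} and the operator $\kappa$. It gives an equivalence $\bK(\cF)\simeq\bK(\cC^{\nil})$, which is again a direct sum over the components. Proposition~\ref{prop:nil} shows that $\T^{\gr}\cap\cC^{\nil}=\T^{\gr}$. Therefore
\begin{equation}\label{eq:red}
i^*\colon\bK(\T_\hbar)\xrightarrow{\ \sim\ }\bK(\T^{\gr}).
\end{equation}
Let $q$ denote the twist $(-1)$. By~\eqref{eq:T2}, the composite $i^*i_*$ induces $1-q$. So~\eqref{eq:loc} and~\eqref{eq:red} identify $\bK(\T^{\dR})$ with the cofiber of $1-q$ on $\bK(\T^{\gr})$.

Finally, consider the constant family $(\fM\times\mathbb{A}^1)/\Gm$. Localization and homotopy invariance for equivariant G-theory~\cite{Th} split over the components in the same way. They give a cofiber sequence and an equivalence
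\[
\bK(\T^{\gr})\to\bK(\T(\mathbb{A}^1))\to\bK(\T),\qquad \bK(\T(\mathbb{A}^1))\xrightarrow{\ \sim\ }\bK(\T^{\gr}).
\]
Hence the forgetful map identifies $\bK(\T)$ with the cofiber of $1-q$ as well. The formula on $K_0$ is clear from the construction.
\end{proof}

It remains to prove the form of d\'evissage used above.

\begin{lemma}\label{lem:dev}
Let $\Phi\colon\mathcal{S}\to\cT$ be a t-exact functor of dg-categories with bounded t-structures and noetherian hearts. Let $z$ be a natural transformation from the identity of $\cT^\heartsuit$ to an autoequivalence, which is nilpotent on each object. Suppose that $\Phi$ identifies $\mathcal{S}^\heartsuit$ with the full subcategory on which $z=0$. Then $\bK(\Phi)$ is an equivalence.
\end{lemma}
\begin{proof}
First let $R=\C$. Negative K-groups vanish by~\cite{AGH}, and the theorem of the heart~\cite{Ba} reduces the claim to the hearts. There it is Quillen's d\'evissage~\cite{Q}, applied to the filtration by kernels of powers of $z$.

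For a smooth algebra $R$, the category $\cT\otimes R$ consists of the compact $R$-modules in $\Ind\cT$. The heart of the category of all such modules is locally noetherian by Hilbert's basis theorem. We claim that each noetherian object $M$ of this heart is compact. It has a resolution by objects $E\otimes R$ with $E\in\cT^\heartsuit$. So $\Hom(M,-)$ commutes with uniformly bounded filtered colimits. Since $R$ is a perfect $R$-bimodule, $M$ is a retract of a finite extension of shifts of $M\otimes_\C R$. Such an extension is a uniformly bounded filtered colimit of compact objects. So the identity of $M$ factors through a compact object, proving the claim.

Thus $\cT\otimes R$ has a bounded t-structure whose heart consists of the noetherian $R$-modules in $\Ind(\cT^\heartsuit)$. The same holds for $\mathcal{S}$. So $\Phi\otimes R$ satisfies the hypotheses of the lemma, and the first paragraph applies to it.
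\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The moduli stack of $G$-bundles}
Let $C$ be a smooth projective curve of genus $g$. In this subsection $G$ is the structure group, $\X=\Bun_G(\chi)$, and $\Omega_\X=\Hig_G(\chi)$. Every quasi-compact open substack of $\X$ is a smooth quotient stack.

The Harder--Narasimhan stratification of $\Hig_G(\chi)$ is a $\Theta$-stratification defined by numerical data. Its centers are stacks of semistable Higgs bundles for Levi subgroups, and these have good moduli spaces; see~\cite{FZ} and~\cite[Section~7]{PT}. So any quasi-compact open union of strata has a stratification as in Assumption~\ref{assum}. We need such open substacks which are themselves cotangent stacks, and those used in~\cite{DG2} will serve.

Let $\alpha_k$ and $\omega_k$ be the simple roots and the fundamental weights, the latter in the rational span of the roots. Let $\rho^\vee$ be the half-sum of the positive coroots. Write $\mu(E)$ and $\mu(E,\phi)$ for the Harder--Narasimhan types of a bundle and of a Higgs bundle, regarded as dominant rational coweights. Put
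\[
h(\mu)=\max_k\frac{\langle\omega_k,\mu\rangle}{\langle\omega_k,\rho^\vee\rangle},\qquad
\U_N=\{E\in\X: h(\mu(E))\le N\},
\]
with $h=0$ if $G$ is a torus. The substacks $\U_N$ are open and quasi-compact, and they exhaust $\X$.

\begin{lemma}\label{lem:HN}
For $N\ge\max(0,2g-2)$, the stack $\Omega_{\U_N}$ is the locus where $h(\mu(E,\phi))\le N$. In particular, it is a union of Harder--Narasimhan strata.
\end{lemma}
\begin{proof}
Let $V_k$ be the irreducible representation of highest weight $n\omega_k$, for a sufficiently divisible $n$. In characteristic zero, Harder--Narasimhan reductions are compatible with associated bundles. So $n\langle\omega_k,\mu(E)\rangle$ is the maximal slope of a subbundle of $E\times^GV_k$, and $n\langle\omega_k,\mu(E,\phi)\rangle$ is the maximal slope of a $\phi$-invariant subbundle. Hence $h(\mu(E,\phi))\le h(\mu(E))$.

Now put $\mu=\mu(E)$ and suppose that $h(\mu)>N$. Let the maximum be attained at $k$. Modulo the center, $h(\mu)\rho^\vee-\mu$ is a non-negative combination of the coroots $\alpha_l^\vee$ with $l\ne k$. Pairing with $\alpha_k$ gives $\langle\alpha_k,\mu\rangle\ge h(\mu)>N$.

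The canonical reduction of $E$ therefore induces a reduction $E_P$ to the $k$-th maximal parabolic subgroup. All Harder--Narasimhan slopes of $\mathrm{ad}(E)/\mathrm{ad}(E_P)$ are at most $-\langle\alpha_k,\mu\rangle<2-2g$. So $\phi$ is a section of $\mathrm{ad}(E_P)\otimes\Omega^1_C$, and it preserves the highest weight line in $E\times^GV_k$. This line has degree $n\langle\omega_k,\mu\rangle$, whence $h(\mu(E,\phi))=h(\mu)>N$.
\end{proof}

\begin{thm}\label{thm:bun}
The categories $\IndL_\hbar(\X)$ and $\IndL_{\hbar,\cN}(\X)$ have the fibers stated in Theorem~\ref{intro:4}. The category $\IndL_\hbar(\X)$ and its fibers at $0$ and $1$ are compactly generated. Their subcategories of compact objects are
\begin{align*}
\LL_\hbar(\X)&=\langle\dots,\T_{1,\hbar},\T_{0,\hbar}\rangle,\\
\LL(\Hig_G(\chi))&=\langle\dots,\T_1,\T_0\rangle,\\
\cD_!(\X)&=\langle\dots,\T_1^{\dR},\T_0^{\dR}\rangle,
\end{align*}
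with components indexed by the Harder--Narasimhan strata. We have $\bK(\T_k^{\dR})\simeq\bK(\T_k)$ for all $k$, and $\bK(\cD_!(\X))\simeq\bK(\LL(\Hig_G(\chi)))$.
\end{thm}
\begin{proof}
The limits defining these categories can be taken over the substacks $\U_N$, or $\Omega_{\U_N}$, for integers $N$ as in Lemma~\ref{lem:HN}. Passing to the fiber at $0$ or $1$ means passing to modules over an algebra, and this commutes with limits. So the description of the fibers follows from Theorems~\ref{thm:family} and~\ref{thm:K}~(2). For the nilpotent fiber at $0$, note that graded objects generate $\LL(\Omega_{\U_N})$, so their Koszul objects generate $\LL_\cN(\Omega_{\U_N})$.

List the connected strata by the least $N$ for which they lie in $\Omega_{\U_N}$, and then by increasing slope. Let $j\colon\U_N\to\U_{N'}$ be the inclusion, with $\Omega_{\U_N}=\fM_k$ and $\Omega_{\U_{N'}}=\fM_m$. Let $\cW_{k,\hbar}\subset\cF(\U_{N'})$ be the preimage of the category $\cW_k$ of Proposition~\ref{prop:sod}. The other components of $\cF(\U_{N'})$ restrict to zero on $\U_N$, since $\gr$ is conservative.

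The functor $j^*\colon\cW_{k,\hbar}\to\cF(\U_N)$ is fully faithful by~\eqref{eq:complete}. Its image contains the standard heart, because equivariant coherent modules extend from $\U_N$ to $\U_{N'}$. So it is an equivalence, and it respects the components. Thus
\[
\LL_\hbar(\U_{N'})=\big\langle\T_{m,\hbar},\dots,\T_{k+1,\hbar},\ j_!\LL_\hbar(\U_N)\big\rangle,
\]
where $j_!$ is fully faithful and left adjoint to $j^*$. The same decomposition holds on both fibers. In particular, $j_!$ specializes to the left adjoints of restriction for $\cD$ and for $\LL$.

By~\cite{DG2}, in the form of~\cite[Proposition~4.26]{T}, a limit of compactly generated categories along functors with such left adjoints is compactly generated. Its compact objects form the union of the categories of compact objects along the left adjoints. This gives the three decompositions. Since $\bK$ commutes with filtered colimits, the last assertion follows from Theorem~\ref{thm:K}~(3).
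\end{proof}

\subsection{Actions with finitely many orbits}

\begin{cor}
Let a connected reductive group $G$ act on a smooth affine variety $Y$ with finitely many orbits. Then $K_0(\LL(\Omega_{Y/G}))$ is free. A basis is given by the classes $[\gr\,\mathrm{IC}(O,\mathcal{V})]$, where $O$ is an orbit, $\mathcal{V}$ is an irreducible equivariant local system on $O$, and $\gr$ is taken for the Hodge filtration.
\end{cor}
\begin{proof}
All equivariant coherent D-modules on $Y$ have finite length, and the simple ones are the $\mathrm{IC}(O,\mathcal{V})$. Each $\mathcal{V}$ has finite monodromy. So $\mathrm{IC}(O,\mathcal{V})$ is a filtered direct summand of a Hodge module, and it lies in $\LL_\hbar$ by Theorem~\ref{thm:hodge}. Now apply Theorem~\ref{thm:K}~(3).
\end{proof}

For example, let $Y/G$ be the stack of representations of a Dynkin quiver of a fixed dimension vector. The Hodge modules underlying Lusztig's canonical basis then give a basis of $K_0$ of the quasi-BPS category of the preprojective algebra, for the parameter $\delta=\omega^{1/2}$.

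\end{document}
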